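\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Transvections and the Grunewald--Lubotzky conjecture]{Transvections of graph products and the Grunewald--Lubotzky conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

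\begin{document}

\begin{abstract}
Let $G$ be a free product of finitely many cyclic groups, at least three of them infinite. We prove that a semisimple representation of $G$ with finite orbit under $\Aut(G)$ has finite image, in every dimension and every characteristic. Hence the inner automorphisms have virtually nilpotent image in every linear representation of $\Aut(G)$. For free groups this proves a conjecture of Grunewald and Lubotzky. The number three is sharp. We give applications to partial conjugations of graph products, to actions on symmetric spaces and buildings, and to finite simple quotients.
\end{abstract}

\maketitle

\section{Introduction}

A finite graph $\Gamma$ with a cyclic group at each vertex determines a graph product $G_\Gamma$, in which the groups at adjacent vertices commute. Right-angled Artin and Coxeter groups arise in this way, and an edgeless graph gives a free product of cyclic groups. Apart from symmetries of the graph and of the vertex groups, $\Aut(G_\Gamma)$ has two kinds of generators. A \emph{partial conjugation} conjugates some of the vertices by a fixed vertex, and a \emph{transvection} multiplies one vertex by a power of another.

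Charney, Ruane, Stambaugh and Vijayan \cite{CRSV} showed that when $\Gamma$ has no separating intersection of links, the partial conjugations generate another graph product. This group contains the inner automorphisms and acts on a right-angled building. They asked whether such actions can be extended to the transvections, possibly after changing the space. Behind this lies a general question: how much of the geometry of $G_\Gamma$ can survive in an action of its whole automorphism group?

The basic test case is the free group $F_n$. The group $\Aut(F_2)$ is CAT(0) \cite{PRW} and linear \cite{DFG,Kr}. For $n\ge3$, Gersten \cite{Ge} proved that $\Aut(F_n)$ is not CAT(0), and Formanek and Procesi \cite{FP} proved that it is not linear. (See \cite{AMP} for other right-angled Artin groups, and \cite{CZZ} for fixed point theorems in low dimensions.) Formanek and Procesi show that the conjugations by a \emph{proper free factor} have virtually solvable image in any representation of $\Aut(F_n)$. Their argument needs a spare generator, so it does not apply to $F_n$ itself. Grunewald and Lubotzky \cite[Section 9]{GL} conjectured that, for $n\geq 3$, the whole of $\Inn(F_n)$ has virtually solvable image in every complex representation of $\Aut(F_n)$.

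The conjecture concerns representations of $F_n$ whose isomorphism classes have finite orbit under $\Aut(F_n)$. Landesman and Litt \cite{LL} proved that these have finite image when the dimension is less than about $\sqrt{n/2}$. Potapchik and Rapinchuk \cite{PR} studied low-dimensional representations of $\Aut(F_n)$, and Farb and Hensel \cite{FH} excluded finite orbits in the homology of finite covers. For surface groups, by contrast, quantum representations give finite mapping class group orbits with large image \cite{KS}.

Our main result, Theorem \ref{main}, has no restriction on the dimension. Let $G$ be a free product of finitely many cyclic groups, at least three of them infinite. \emph{An irreducible representation of $G$ over an algebraically closed field has finite orbit under $\Aut(G)$ if and only if it has finite image.} It follows that $\Inn(G)$ is virtually nilpotent in every linear representation of $\Aut(G)$ (Corollary \ref{GL}), which proves the conjecture. In characteristic zero we also classify the finite orbits of the much smaller group $\IA(G)$ of automorphisms that act trivially on the abelianization. The irreducible representations in such orbits are those with finite projective image.

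The proof uses the two kinds of automorphisms for different purposes. Transvections control two free factors $A$ and $B$ which together generate $G$, by the arguments of Gersten and Formanek--Procesi. Partial conjugations supply the monodromy of a family of punctured spheres, so a finite orbit gives a local system on an algebraic surface, as in \cite{LL}. The family has a singular fiber whose two components carry $A$ and $B$. The main difficulty is that two unipotent groups can generate a group which is far from solvable. Each component comes with a monodromy filtration, and Proposition \ref{gluing} shows that the two filtrations are equal. This removes the unipotent parts and makes the images of $A$ and $B$ finite. A theorem on the monodromy of reducible curves then finishes the proof.

Section \ref{consequences} draws consequences for general graph products and for finite simple quotients of $F_n$. It also shows that if $\Aut(G)$ acts on a symmetric space or Bruhat--Tits building through the associated algebraic group, with no fixed point at infinity, then $G$ acts through a finite group. All representations in this paper are finite dimensional.

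\section{Free products and an associated surface}\label{surface}

Unless stated otherwise,
\[
G=\langle x_1\rangle*\dots*\langle x_n\rangle
\]
is a free product of nontrivial cyclic groups in which $x_1,x_2,x_3$ have infinite order. We write $\iota(g)$ for the inner automorphism $h\mapsto ghg^{-1}$.

\begin{definition}
An element of $G$ is \emph{primitive} if it equals $\alpha(x_1)$ for some $\alpha\in\Aut(G)$. A subgroup is a \emph{corank one factor} if it equals $\alpha(\langle x_2,\dots,x_n\rangle)$ for some $\alpha\in\Aut(G)$.
\end{definition}

The two subgroups
\[
A=\langle x_1,x_2\rangle,\qquad B=\langle x_1x_2,x_3,\dots,x_n\rangle
\]
generate $G$ and share the primitive element $x_1x_2$. The group $B$ is a corank one factor, and $A$ lies in the corank one factor $\langle x_i: i\ne3\rangle$. Each of $A$ and $B$ is generated by finitely many elements that are primitive or of finite order.

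We now realize this decomposition by a degenerating family of curves. Choose distinct points $a_2=0,a_3,\dots,a_n$ in $\C$ and put
\[
U=\{(t,z)\in\C^2:\ t,z\notin\{a_2,\dots,a_n\},\ z\ne t\}.
\]
The map $f(t,z)=t$ is a fiber bundle over $\C\smallsetminus\{a_2,\dots,a_n\}$. Its fiber $\Sigma_t$ is the plane punctured at $t,a_2,\dots,a_n$. The base is aspherical, so the free group $F=\pi_1(\Sigma_t)$ is a normal subgroup of $\pi_1(U)$.

Let $\overline X$ be the blow-up of $\PP^1\times\PP^1$ at the points $(a,a)$ for $a\in\{a_2,\dots,a_n,\infty\}$. The map $f$ extends to $\overline X\to\PP^1$. The \emph{boundary} $\overline X\smallsetminus U$ is a simple normal crossing divisor, made up of $n+1$ disjoint sections and the singular fibers $f^{-1}(a)$. Each singular fiber is reduced and consists of two rational curves meeting at one node. The exceptional curve meets the sections $z=t$ and $z=a$, and the other curve meets the remaining sections.

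Write $D_1$ for the exceptional curve over $t=0$, and $D_2$ for the other component of that fiber. At the node $p$ we have coordinates $u=z$ and $v=t/z$, with
\[
f=uv,\qquad D_1=\{u=0\},\qquad D_2=\{v=0\}.
\]
Take the base point $(u,v)=(\epsilon,\epsilon)$ with $\epsilon$ small. Let $T_1$ and $T_2$ be the loops that rotate $u$ and $v$ respectively. They commute, and
\[
\gamma=T_1T_2^{-1}
\]
is the \emph{vanishing cycle}, the circle $|z|=\epsilon$ in the fiber. This circle cuts the fiber into two pieces, with fundamental groups $H_1,H_2\subset F$. The $i$-th piece is homotopy equivalent to the curve $D_i^\circ$ obtained from $D_i$ by deleting its intersections with the other boundary components. For a suitable tubular neighborhood $\Omega_i$ of $D_i$, the set $\Omega_i\cap U$ is homotopy equivalent to an oriented circle bundle over $D_i^\circ$ with fiber $T_i$. Therefore
\begin{equation}\label{sides}
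F=\langle H_1,H_2\rangle,\qquad T_i\text{ commutes with }H_i,
\end{equation}
and the image of $\pi_1(\Omega_i\cap U)$ in $\pi_1(U)$ is $\langle H_i,T_i\rangle$. The same description holds at every singular fiber, after moving the base point.

Choose standard loops $\xi_1,\dots,\xi_n$ around $t,a_2,\dots,a_n$ which freely generate $F$, with
\[
\gamma=\xi_1\xi_2,\qquad H_1=\langle\xi_1,\xi_2\rangle,\qquad H_2=\langle\gamma,\xi_3,\dots,\xi_n\rangle.
\]
Map $F$ onto $G$ by $\xi_i\mapsto x_i$. Then $H_1$ maps onto $A$, and $H_2$ maps onto $B$.

\begin{lemma}\label{topology}
\begin{enumerate}
\item There is a homomorphism $\kappa:\pi_1(U)\to\IA(G)$ with $\kappa(\xi_i)=\iota(x_i)$ for all $i$.
\item The vanishing cycle of any singular fiber, and the meridian of any boundary section, maps to an element of $G$ which is primitive or of finite order.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The monodromy of the bundle preserves orientation and fixes every puncture. So conjugation by an element of $\pi_1(U)$ sends each $\xi_i$ to an $F$-conjugate of itself. It therefore preserves the kernel of $F\to G$, and the induced automorphism of $G$ is trivial on the abelianization.

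(2) Let $\delta$ be a simple closed curve in the punctured plane that encloses the $i$-th puncture, where $x_i$ has infinite order. There is a basis $\eta_1,\dots,\eta_n$ of $F$, with $\eta_j$ conjugate to $\xi_j$, such that $\delta^{\pm1}$ is conjugate to a product of distinct $\eta_j$, one of them $\eta_i$. The automorphism $\xi_j\mapsto\eta_j$ descends to $G$. A product of distinct generators of $G$ that includes $x_i$ is obtained from $x_i$ by transvections. Hence the image of $\delta$ is primitive.

Every vanishing cycle, and the meridian of $z=\infty$, encloses the first or the second puncture. The meridians of the other sections map to conjugates of the $x_i$.
\end{proof}

A nilpotent endomorphism $N$ of an object $E$ in an abelian category has a \emph{monodromy filtration} $W=W(N)$. This is the unique finite increasing filtration such that $NW_j\subset W_{j-2}$ and $N^j:\Gr^W_j\to\Gr^W_{-j}$ is an isomorphism for $j\geq0$. If $k\ge1$ and $N^{k+1}=0$, then
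\begin{equation}\label{extreme}
W_{-k-1}=0,\quad W_{-k}=\im N^k,\quad W_{k-1}=\ker N^k,\quad W_k=E,
\end{equation}
and $W$ induces on $W_{k-1}/W_{-k}$ the monodromy filtration of the induced endomorphism \cite[1.6.1]{De}. We say that an operator \emph{lowers $W$ by two} if it maps $W_j$ into $W_{j-2}$ for all $j$.

\begin{lemma}\label{filtrations}
Let $N,N'$ be nilpotent endomorphisms of a finite dimensional vector space. If $N'$ lowers $W(N)$ by two and $N$ lowers $W(N')$ by two, then $W(N)=W(N')$.
\end{lemma}

\begin{proof}
Write $W,W'$ for the two filtrations. Let $k\geq0$ be minimal with $N^{k+1}=N'^{\,k+1}=0$. We induct on $k$, the case $k=0$ being clear. Since $N'$ lowers $W$ by two, \eqref{extreme} gives
\[
W'_{-k}=\im N'^{\,k}\subset W_{-k},\qquad W_{k-1}\subset\ker N'^{\,k}=W'_{k-1}.
\]
By symmetry both inclusions are equalities. Now apply the inductive hypothesis to $W_{k-1}/W_{-k}$.
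\end{proof}

We need two theorems from algebraic geometry. The first is part of Kashiwara's conjecture for perverse sheaves. Drinfeld \cite{Dr} deduced it from de Jong's conjecture, the required cases of which are proved in \cite{BK,Ga}. An analytic proof is due to Mochizuki \cite{Mo}, building on Sabbah \cite{Sa}. We normalize the nearby cycle functor $\psi_f$ so that it preserves perverse sheaves.

\begin{theorem}[\cite{Dr,BK,Ga,Mo}]\label{Kashiwara}
Let $f$ be a regular function on a smooth complex algebraic variety, and let $\mathcal M$ be a semisimple perverse sheaf on it, with complex coefficients. Let $N$ be the logarithm of the unipotent part of the monodromy of $\psi_f\mathcal M$. Then each $\Gr^{W(N)}_j\psi_f\mathcal M$ is a semisimple perverse sheaf on $f^{-1}(0)$.
\end{theorem}

The second goes back to Lasell--Ramachandran \cite{LR} and Zuo \cite{Zu}. The two cases below are contained in Theorem A of \cite{DY1} and Theorem A of \cite{DY2}, respectively.

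\begin{theorem}[\cite{LR,Zu,DY1,DY2}]\label{chains}
Let $Z$ be a connected closed curve in a smooth complex projective variety $Y$. Let $\theta$ be a representation of $\pi_1(Y)$ which is either complex and semisimple, or defined over a field of positive characteristic. Suppose that $\theta$ is trivial on the fundamental group of the normalization of each irreducible component of $Z$. Then $\theta$ has finite image on $\pi_1(Z)$.
\end{theorem}

The next proposition is the central step. The comparison of filtrations in its proof is modeled on the behavior of commuting monodromies in Hodge theory \cite{CK}.

\begin{proposition}\label{gluing}
Let $E$ be a semisimple complex representation of $\pi_1(U)$. Suppose that, for $i=1,2$, the element $\gamma$ is diagonalizable on every composition factor of $E|_{H_i}$. Then $E|_{H_1}$ and $E|_{H_2}$ are semisimple.
\end{proposition}

\begin{proof}
Let $N_i$ be the logarithm of the unipotent part of $T_i$ on $E$, and put $W^i=W(N_i)$. By \eqref{sides}, $H_i$ preserves $W^i$. Since $T_1$ and $T_2$ commute,
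\[
\nu=N_1-N_2
\]
is the logarithm of the unipotent part of $\gamma$.

\emph{Step 1: each $\Gr^{W^i}_jE$ is a semisimple $H_i$-module.}
Let $X$ be the open subvariety of $\overline X$ obtained by deleting the boundary sections and all singular fibers other than $f^{-1}(0)$. Let $\mathcal L$ be the local system on $U$ given by $E$. Its intermediate extension $\mathcal M$ to $X$ is a semisimple perverse sheaf. Put $\mathcal K=\psi_f\mathcal M$, with its monodromy filtration $W$. This depends only on $\mathcal L$.

The map $f$ is a submersion along $D_i^\circ$. So $\mathcal K|_{D_i^\circ}$ is, up to shift, the restriction of $\mathcal L$ to the corresponding piece of a nearby fiber. Use the punctured discs $\{v=\epsilon\}$ and $\{u=\epsilon\}$ to identify the stalks at $(0,\epsilon)$ and $(\epsilon,0)$ with $E$. Then $\mathcal K|_{D_i^\circ}$ is the representation $E|_{H_i}$, and the monodromy of nearby cycles acts on it as $T_i$ (or its inverse, depending on conventions). Restriction to an open set is exact, so $W$ restricts to $W^i$. The claim now follows from Theorem \ref{Kashiwara}.

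In particular, the hypothesis implies that $\gamma$ is diagonalizable on each $\Gr^{W^i}_jE$.

\emph{Step 2: $\nu$ lowers both $W^1$ and $W^2$ by two.}
Both filtrations are compatible with the decomposition of $E$ into generalized eigenspaces $E_\lambda$ of $\gamma$. We first treat $E_1$.

On a small neighborhood of the node $p$ in $\{uv=0\}$, the function $g=u+v$ is a finite map to a disc, and it is an isomorphism on each branch. Thus $g_*$ is exact on perverse sheaves. Let $\Psi$ and $\Phi$ be the unipotent nearby and vanishing cycle functors at the center of the disc. They are exact, and there are natural maps
\[
\Psi\xrightarrow{\ \mathrm{can}\ }\Phi\xrightarrow{\ \mathrm{var}\ }\Psi
\]
whose composite is the monodromy minus the identity. By the identifications in Step 1, $\Psi(g_*\mathcal K)=E_1\oplus E_1$. The monodromy acts on the two summands as $\gamma^{\mp1}$ and $\gamma^{\pm1}$, and $W$ induces the filtration $W^1\oplus W^2$.

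By Theorem \ref{Kashiwara}, $\Gr^W_j\mathcal K$ is, near $p$, a direct sum of a sheaf supported at $p$ and of intermediate extensions of local systems on the two punctured branches. These local systems have diagonalizable monodromy, by Step 1. Hence $g_*\Gr^W_j\mathcal K$ is a direct sum of objects of three kinds:
\begin{itemize}
\item a sheaf supported at the center, for which $\Psi=0$;
\item a shifted constant sheaf, for which $\Phi=0$;
\item the intermediate extension of a nontrivial local system of rank one, for which $\Psi=0$.
\end{itemize}
In each case $\mathrm{can}$ and $\mathrm{var}$ both vanish. By exactness and naturality, each of these two maps for $g_*\mathcal K$ sends the $j$-th step of the filtration into the $(j-1)$-st. Their composite therefore lowers the filtration by two. So $\gamma-1$, and with it $\nu=\log\gamma$, lowers both $W^1$ and $W^2$ by two on $E_1$.

For a general eigenvalue $\lambda$, pull back a character of $\pi_1(\C^*)$ under $z-t:U\to\C^*$ to obtain a character $\chi$ of $\pi_1(U)$ with $\chi(\gamma)=\lambda^{-1}$. The representation $E\otimes\chi$ satisfies the hypotheses of the proposition and has the same $N_1$ and $N_2$. Its generalized $1$-eigenspace is $E_\lambda$, so the preceding argument applies.

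\emph{Step 3.}
By Step 2, $N_2=N_1-\nu$ lowers $W^1$ by two, and $N_1=N_2+\nu$ lowers $W^2$ by two. Lemma \ref{filtrations} gives $W^1=W^2$. This filtration is preserved by $H_1$ and $H_2$, hence by $F$. Since $F$ is normal in $\pi_1(U)$, it acts semisimply on $E$ by Clifford's theorem. Thus $E$ is isomorphic to its associated graded as an $F$-module, and Step 1 completes the proof.
\end{proof}

\begin{proposition}\label{finite}
Let $\theta$ be a representation of $\pi_1(U)$ which is either complex and semisimple, or defined over a field of positive characteristic. Suppose that $\theta(H_1)$ and $\theta(H_2)$ are finite, and that the meridian of every boundary component has finite order under $\theta$. Then $\theta(F)$ is finite.
\end{proposition}

\begin{proof}
The local fundamental group of $U$ at a boundary point is abelian and generated by meridians, so it has finite image. These images fall into finitely many conjugacy classes. By \eqref{sides}, the two groups $\theta(\langle H_i,T_i\rangle)$ are also finite. The finitely generated linear group $\theta(\pi_1(U))$ is residually finite. It therefore has a normal subgroup of finite index that meets all these finite subgroups trivially. Let $U_0\to U$ be the corresponding finite cover.

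Normalize $\overline X$ in $U_0$ and resolve the singularities. This gives a smooth projective surface $Y\supset U_0$ and a morphism $q:Y\to\overline X$ extending the cover. A meridian of a component of $Y\smallsetminus U_0$ maps into a local fundamental group of $U$, so $\theta$ kills it. Hence $\theta|_{\pi_1(U_0)}$ factors through $\pi_1(Y)$. In the complex case it is still semisimple.

Let $Z$ be a connected component of $q^{-1}(D_1\cup D_2)$. Each irreducible component of $Z$ lies in a connected component $\Omega'$ of $q^{-1}(\Omega_1)$ or of $q^{-1}(\Omega_2)$. The map $\pi_1(\Omega'\cap U_0)\to\pi_1(\Omega')$ is onto, and $\theta$ is trivial on the first group by the choice of $U_0$. So Theorem \ref{chains} applies, and $\pi_1(Z)$ has finite image.

Choose a neighborhood of $Z$ that deformation retracts onto $Z$. Since $f\circ q$ is proper, this neighborhood contains a connected component of $q^{-1}(\Sigma_t)$ for small $t\neq0$. That component is a finite cover of $\Sigma_t$. Thus a subgroup of finite index in $F$ has finite image.
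\end{proof}

\section{Automorphism groups and finite orbits}

Let $K$ be an algebraically closed field. We call a representation \emph{projectively finite} if its image in the projective linear group is finite. We begin with the constraints imposed by transvections. The following lemma is a version of the arguments in \cite{FP} and \cite{Ge}; see also \cite{PR}.

\begin{lemma}\label{transvections}
Let $P$ be a corank one factor of $G$.
\begin{enumerate}
\item If $\theta$ is a complex representation of $\IA(G)$, then every composition factor of $\theta\circ\iota|_P$ is projectively finite.
\item If $\theta$ is a representation of $\Aut(G)$ over $K$, then for every $a\in P$ the eigenvalues of $\theta\iota(a)$ are roots of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a homomorphism $\ell:K^*\to\R$. Given commuting invertible matrices $g,h$, triangularize them simultaneously, with diagonal entries $g_j,h_j$, and set
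\[
\langle g,h\rangle=\sum_j\ell(g_j)\ell(h_j),\qquad \|g\|^2=\langle g,g\rangle.
\]
If $E_\lambda$ denotes the generalized $\lambda$-eigenspace of $g$, then
\[
\langle g,h\rangle=\sum_\lambda\ell(\lambda)\,\ell(\det h|_{E_\lambda}).
\]
So $\langle g,\cdot\rangle$ is a homomorphism from the centralizer of $g$ to $\R$. Moreover $\|g\|$ is invariant under conjugation, and it vanishes for every choice of $\ell$ exactly when all eigenvalues of $g$ are roots of unity. We suppress $\theta$ inside these symbols.

For any automorphism $\tau$ and any $a,y\in G$, the identity $\tau\iota(y)\tau^{-1}=\iota(\tau(y))$ gives
\begin{equation}\label{conjugate}
\tau(y)=a^{-1}y\quad\Longrightarrow\quad \iota(y)\,\tau\,\iota(y)^{-1}=\iota(a)\,\tau.
\end{equation}
Write $G=P*\langle y\rangle$ with $y$ of infinite order. For $a\in P$, let $\sigma_a$ be the automorphism that fixes $P$ and sends $y$ to $a^{-1}y$. It commutes with $\iota(P)$. Whenever $\sigma_a$ is in the domain of $\theta$, \eqref{conjugate} gives $\|\iota(a)\sigma_a\|=\|\sigma_a\|$, that is,
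\begin{equation}\label{pairing}
\|\iota(a)\|^2=-2\langle\sigma_a,\iota(a)\rangle.
\end{equation}

(1) If $a\in[P,P]$, then $\sigma_a\in\IA(G)$. The homomorphism $b\mapsto\langle\sigma_a,\iota(b)\rangle$ on $P$ vanishes at $a$. By \eqref{pairing}, the eigenvalues of $\theta\iota(a)$ are roots of unity. They have bounded degree over a fixed finitely generated field, so their orders are bounded independently of $a$.

Let $H$ be the Zariski closure of the image of $P$ on a composition factor. Then $H$ is reductive, and so is its normal subgroup $[H,H]$, which is the closure of the image of $[P,P]$. The bound on the eigenvalues shows that $[H,H]$ contains no nontrivial torus. Hence $[H,H]$ is finite, and the identity component of $H$ is central. By Schur's lemma that component consists of scalars.

(2) Let $\tau$ send $x_2$ to $x_1^{-1}x_2$ and $x_3$ to $x_1^{-2}x_3$, and fix the other generators. It commutes with $\iota(x_1)$. By \eqref{conjugate}, the polynomial
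\[
\|\iota(x_1)^k\tau\|^2=k^2\|\iota(x_1)\|^2+2k\langle\iota(x_1),\tau\rangle+\|\tau\|^2
\]
takes the same value at $k=0,1,2$. So $\|\iota(x_1)\|=0$, and therefore $\|\iota(b)\|=0$ for every primitive $b$. The same holds for $b$ of finite order. Elements of these two kinds generate $P$, so the homomorphism $b\mapsto\langle\sigma_a,\iota(b)\rangle$ vanishes on $P$ for every $a\in P$. Now apply \eqref{pairing}.
\end{proof}

The group $\Aut(G)$ acts on isomorphism classes of representations of $G$ by precomposition. A finite orbit gives rise to a representation of the acting group, by a standard construction.

\begin{lemma}\label{extension}
Let $\mathcal A$ be $\Aut(G)$ or $\IA(G)$, and let $\rho:G\to\GL(V)$ be an irreducible representation over $K$ with finite $\mathcal A$-orbit. There is a representation $\theta:\mathcal A\to\GL(E)$ with the following properties.
\begin{enumerate}
\item $\theta\circ\iota$ is the direct sum of the conjugation actions on $\End(V)$ given by finitely many representations $\rho\circ\alpha$, with $\alpha\in\mathcal A$. One of them is $\rho$.
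\item The centralizer of $\theta(\Inn(G))$ in $\theta(\mathcal A)$ is finite.
\item If $K=\C$, every subgroup of $\mathcal A$ containing $\Inn(G)$ acts semisimply on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer $\Lambda\subset\mathcal A$ of the class of $\rho$ has finite index and contains $\Inn(G)$. For $\alpha\in\Lambda$, write $\rho\circ\alpha=h_\alpha\rho h_\alpha^{-1}$. By Schur's lemma, $\alpha\mapsto h_\alpha$ is a homomorphism $\Lambda\to\PGL(V)\subset\GL(\End V)$. Let $\theta$ be the induced representation of $\mathcal A$, and let $\Lambda_0\supset\Inn(G)$ be the normal core of $\Lambda$. Then $E|_{\Lambda_0}$ is a direct sum of copies of $\End(V)$. On each copy $\Lambda_0$ acts through $\PGL(V)$, and $G$ acts through some $\rho\circ\alpha$. This proves (1).

An irreducible representation $\rho'$ of $G$ on $V$ has finite centralizer in $\PGL(V)$. Indeed, an element of this centralizer conjugates $\rho'$ to $\chi\rho'$ for a character $\chi$ with $\chi^{\dim V}=1$. There are finitely many such $\chi$, and $\chi$ determines the element. This proves (2), since $\Lambda_0$ has finite index.

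Finally, let $\Inn(G)\subset\Pi\subset\mathcal A$. Each image of $\Pi\cap\Lambda_0$ in $\PGL(V)$ is irreducible, so it has reductive Zariski closure. Hence $\Pi\cap\Lambda_0$ acts semisimply on $E$. It has finite index in $\Pi$, which proves (3).
\end{proof}

We can now combine the transvections with the surface of Section \ref{surface}.

\begin{theorem}\label{main}
Let $G$ be a free product of finitely many cyclic groups, at least three of them infinite. Let $\rho$ be an irreducible representation of $G$ over an algebraically closed field $K$.
\begin{enumerate}
\item The isomorphism class of $\rho$ has finite orbit under $\Aut(G)$ if and only if $\rho$ has finite image.
\item If $K$ has characteristic zero, the isomorphism class of $\rho$ has finite orbit under $\IA(G)$ if and only if $\rho$ is projectively finite.
\end{enumerate}
\end{theorem}

\begin{proof}
There are only finitely many homomorphisms from $G$ to a given finite group. Also, $\IA(G)$ fixes $\det\rho$, and a projective representation of $G$ has only finitely many lifts with a given determinant. These remarks give the two ``if'' statements.

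Suppose that $\rho$ has finite $\Aut(G)$-orbit. Then so does $\det\rho$. If $x_i$ has infinite order, choose another such generator $x_j$. The elements $x_jx_i^k$, $k\in\Z$, are all primitive, so $\det\rho$ takes finitely many values on them. Hence $\det\rho$ has finite image, and $\rho$ has finite image as soon as it is projectively finite.

It is therefore enough to prove that $\rho$ is projectively finite in two cases:
\begin{itemize}
\item $K$ has characteristic zero, and $\rho$ has finite orbit under $\mathcal A=\IA(G)$;
\item $K$ has positive characteristic, and $\rho$ has finite orbit under $\mathcal A=\Aut(G)$.
\end{itemize}
In the first case we may assume $K=\C$, because $\rho$ is defined over a finitely generated field. Let $\theta$ be given by Lemma \ref{extension}, and view $E$ as a representation of $\pi_1(U)$ through the map $\kappa$ of Lemma \ref{topology}. In the first case this representation is semisimple, by Lemma \ref{extension}(3). We claim that
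\begin{equation}\label{claim}
\theta\iota(A)\text{ and }\theta\iota(B)\text{ are finite, and }\theta\iota(g)\text{ has finite order for all primitive }g.
\end{equation}

\emph{Positive characteristic.} Let $P$ be a corank one factor. By Lemma \ref{transvections}(2), every element of $\theta\iota(P)$ has a unipotent power, and so has finite order. A finitely generated linear torsion group is finite, by Schur's theorem. Each of $A$ and $B$, and each primitive element, lies in some corank one factor. This proves \eqref{claim}.

\emph{Characteristic zero.} By Lemma \ref{transvections}(1), the composition factors of $E$ under $A$ and under $B$ are projectively finite. In particular $\gamma$ is diagonalizable on each of them. By Proposition \ref{gluing}, $E$ is the direct sum of its composition factors under $A$, and likewise under $B$. A subgroup of finite index acts by scalars on each summand. Hence $\theta\iota(A)$ and $\theta\iota(B)$ have centers of finite index.

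Some power of $\theta\iota(x_1x_2)$ is then central in both groups, so it centralizes $\theta(\Inn(G))$. By Lemma \ref{extension}(2), $\theta\iota(x_1x_2)$ has finite order. Thus some power of $\rho(x_1x_2)$ is scalar.

This conclusion holds for every irreducible complex representation with finite $\IA(G)$-orbit. Since $\IA(G)$ is normal in $\Aut(G)$, it holds for $\rho\circ\alpha$ for every $\alpha\in\Aut(G)$. So $\rho(g)$ has a scalar power for every primitive $g$. By Lemma \ref{extension}(1), $\theta\iota(g)$ has finite order for every primitive $g$.

The groups $\theta\iota(A)$ and $\theta\iota(B)$ are now generated by finitely many elements of finite order, so they have finite abelianizations. Their commutator subgroups are finite too, because their centers have finite index. This proves \eqref{claim}.

\emph{Conclusion.} We verify the hypotheses of Proposition \ref{finite} for $\theta\kappa$. The images of $H_1$ and $H_2$ are finite by \eqref{claim}. By \eqref{claim} and Lemma \ref{topology}(2), the meridians of the sections and all the vanishing cycles have finite order.

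Consider a singular fiber, with meridians $T_1',T_2'$ and vanishing cycle $T_1'T_2'^{-1}$. If the vanishing cycle has order $k$ under $\theta\kappa$, then $\theta\kappa(T_1')^k=\theta\kappa(T_2')^k$. By \eqref{sides} for this fiber, this element commutes with the images of both sides of the vanishing cycle. Hence it centralizes $\theta\kappa(F)=\theta(\Inn(G))$, and it has finite order by Lemma \ref{extension}(2). So $T_1'$ and $T_2'$ have finite order under $\theta\kappa$.

Proposition \ref{finite} shows that $\theta(\Inn(G))$ is finite. By Lemma \ref{extension}(1), $\rho$ is projectively finite.
\end{proof}

If any representation of $G$ has finite orbit, then so does each of its composition factors. Part (1) of the theorem therefore holds for semisimple representations. It also shows that an arbitrary representation with finite $\Aut(G)$-orbit has \emph{virtually unipotent} image, meaning that a subgroup of finite index consists of unipotent matrices. Such a group is virtually nilpotent.

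\begin{corollary}\label{GL}
Let $G$ be as in Theorem \ref{main}; for instance, $G=F_n$ with $n\geq3$.
\begin{enumerate}
\item If $\Lambda$ has finite index in $\Aut(G)$, then $\Lambda\cap\Inn(G)$ has virtually unipotent image in every representation of $\Lambda$ over any field. In positive characteristic the image is finite.
\item If $\Lambda$ has finite index in $\IA(G)$, then $\Lambda\cap\Inn(G)$ has virtually solvable image in every complex representation of $\Lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
After inducing and extending scalars, we may assume that $\Lambda$ is the whole of $\Aut(G)$ or $\IA(G)$ and that the field is algebraically closed. If $\theta$ is a representation of $\Lambda$, then $\Lambda$ fixes the isomorphism class of $\theta\circ\iota$. Apply Theorem \ref{main} to its composition factors. In positive characteristic, a finitely generated unipotent group is finite.
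\end{proof}

The hypothesis on the number of infinite factors is best possible.

\begin{corollary}\label{sharp}
Let $G$ be any free product of finitely many cyclic groups which is not virtually cyclic. Then $\Inn(G)$ has virtually solvable image in every complex representation of $\Aut(G)$ if and only if at least three factors are infinite.
\end{corollary}

\begin{proof}
Suppose that at most two factors are infinite. By killing some of the finite factors we obtain a quotient $\overline G$ which is one of
\[
F_2,\qquad \Z/m*\Z,\qquad \Z/m*\Z/k,\qquad \Z/2*\Z/2*\Z/2,
\]
where $m,k\ge2$ and $(m,k)\neq(2,2)$. Automorphisms of $G$ permute the conjugacy classes of the finite factors. So a subgroup of finite index in $\Aut(G)$, containing $\Inn(G)$, maps to $\Aut(\overline G)$.

In the two middle cases $\Out(\overline G)$ is finite, so $\Aut(\overline G)$ is virtually free. In the other two cases $\Aut(\overline G)\cong\Aut(F_2)$ (see \cite{PRW}), which is linear \cite{DFG,Kr}. Pull back a faithful complex representation of $\Aut(\overline G)$ and induce it to $\Aut(G)$. The image of $\Inn(G)$ then surjects onto $\overline G$, which is not virtually solvable. The converse is Corollary \ref{GL}.
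\end{proof}

\section{Geometric and algebraic consequences}\label{consequences}

We return first to the problem of extending actions to the full automorphism group. For the classical spaces of nonpositive curvature the obstruction is very strong, even if the action is not required to be proper or cocompact.

\begin{corollary}\label{buildings}
Let $G$ be as in Theorem \ref{main}, and let $\Lambda$ have finite index in $\Aut(G)$. Let $\mathbf H$ be a connected semisimple group over a local field $k$, and let $X$ be its symmetric space or Bruhat--Tits building. If a homomorphism $\Lambda\to\mathbf H(k)$ has no fixed point in $\partial X$, then $\Lambda\cap\Inn(G)$ has finite image.
\end{corollary}

\begin{proof}
In positive characteristic this is Corollary \ref{GL}(1). In characteristic zero, let $\mathbf U$ be the identity component of the Zariski closure of the image of $\Lambda\cap\Inn(G)$. It is a unipotent $k$-subgroup normalized by the image of $\Lambda$. If $\mathbf U\neq1$, then its normalizer lies in a proper parabolic $k$-subgroup \cite{BT}, and so fixes a point of $\partial X$.
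\end{proof}

For a general graph, the theorem applies to any large enough set of vertices that can be transvected onto one another.

\begin{corollary}\label{graphs}
Let $G_\Gamma$ be a graph product of cyclic groups. Let $\Delta$ be a set of vertices that all have the same link $L$, at least three of them of infinite order. In every linear representation of $\Aut(G_\Gamma)$, each of the following subgroups has virtually unipotent image:
\begin{enumerate}
\item the group generated by the inner automorphisms $\iota(v)$, $v\in\Delta$;
\item for each component $C$ of $\Gamma\smallsetminus(\Delta\cup L)$, the group generated by the partial conjugations of $C$ by the vertices of $\Delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
No two vertices of $\Delta$ are adjacent, so they generate a free product $G_\Delta$ as in Theorem \ref{main}. Every automorphism $\alpha$ of $G_\Delta$ extends to an automorphism $\hat\alpha$ of $G_\Gamma$ that fixes the other vertices.

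For $g\in G_\Delta$, let $\phi(g)$ be $\iota(g)$ in case (1). In case (2), let it be the automorphism that sends $c\mapsto g^{-1}cg$ for the vertices $c\in C$ and fixes all other vertices. In both cases $\phi$ is a homomorphism onto the group in question, and $\hat\alpha\phi(g)\hat\alpha^{-1}=\phi(\alpha(g))$. So for any representation $\theta$ of $\Aut(G_\Gamma)$, the class of $\theta\circ\phi$ is fixed by $\Aut(G_\Delta)$. Apply Theorem \ref{main} to its composition factors.
\end{proof}

Chen, Lubotzky and Tiep \cite{CLT} found infinitely many finite simple groups of bounded Lie rank that are quotients of $F_2$ by characteristic subgroups. Wiegold's conjecture predicts that $F_n$ has no nonabelian simple quotient of this kind when $n\geq3$. Because Theorem \ref{main} holds in every characteristic, it confirms the prediction in each bounded rank, with finitely many possible exceptions.

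\begin{corollary}\label{simple}
Fix $n\ge3$ and $d\geq2$. Only finitely many nonabelian finite simple groups are quotients of $F_n$ by a characteristic subgroup and embed in $\PGL_d$ of some field.
\end{corollary}

\begin{proof}
Suppose that $S_1,S_2,\dots$ are such groups, with orders tending to infinity. A finite simple subgroup of $\PGL_d$ acts projectively faithfully on some composition factor. After passing to a subsequence and decreasing $d$, we may therefore assume that $S_i\subset\PGL_d(K_i)$ is irreducible, with $K_i$ algebraically closed. Lift $F_n\to S_i$ to $\rho_i:F_n\to\SL_d(K_i)$.

The subgroup $\Lambda\subset\Aut(F_n)$ of automorphisms with determinant one on the abelianization has index two, and it is perfect since $n\geq3$. The group $\Out(S_i)$ is solvable, by the classification of finite simple groups. Hence $\Lambda$ acts on $S_i$ by inner automorphisms. For $\alpha\in\Lambda$, the representation $\rho_i\circ\alpha$ is thus conjugate to $\chi\rho_i$ for some character $\chi$ with $\chi^d=1$.

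Let $\rho$ be the ultraproduct of the $\rho_i$ along a nonprincipal ultrafilter. For each $i$, the words of length at most $d^2$ span the full matrix algebra under $\rho_i$, so $\rho$ is irreducible. For $\alpha\in\Lambda$, the representation $\rho\circ\alpha$ is again conjugate to some $\chi\rho$ with $\chi^d=1$. So $\rho$ has finite orbit, and it has finite image by Theorem \ref{main}.

The kernel of $\rho$ is then finitely generated, so it lies in the kernel of $\rho_i$ for infinitely many $i$. This bounds the orders of these $S_i$, which is a contradiction.
\end{proof}

Two limits of the method should be noted. Transvections by elements of a free factor are needed to control both sides of the vanishing cycle. Our results therefore do not decide whether the partial conjugations alone generate a linear group, or whether the automorphism group of a right-angled Coxeter group is always linear. Also, Theorems \ref{Kashiwara} and \ref{chains} concern linear representations, and we do not know an analogue of Corollary \ref{buildings} for semisimple actions on arbitrary CAT(0) spaces.

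\end{document}
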